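\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\UH}{\mathbf{H}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Quantum Unique Ergodicity on Submanifolds]{Quantum Unique Ergodicity on Submanifolds of Arithmetic Quotients of $\UH^n$}
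\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J. Toth and S. Zelditch showed that on a manifold with ergodic geodesic flow almost all eigenfunctions equidistribute on a given asymmetric hypersurface. We consider the restriction problem for individual Hecke--Maass forms on compact congruence quotients of $\UH^n$ defined over a totally real field of degree $n$. We prove that there is an absolute constant $c>0$ such that dihedral forms with spectral parameters in $[t^{1/2},t]$ equidistribute, with a power saving in $t$, on every smooth submanifold of codimension at most $cn$. No condition of curvature, asymmetry or rationality is imposed on the submanifold. The same holds for all Hecke--Maass forms in this range outside a very sparse set which does not depend on the submanifold, and without exceptions if the Lindel\"of hypothesis is true.
\end{abstract}

\maketitle

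\section{Introduction}
Let $Y$ be a compact Riemannian manifold with volume measure $\mu$, and let $\phi$ run through a sequence of Laplace eigenfunctions with increasing eigenvalue, normalized so that $|\phi|^2$ has mean $1$. For $Y$ of negative curvature Z. Rudnick and P. Sarnak \cite{RS} conjectured that $|\phi|^2d\mu\to d\mu$. This property is called quantum unique ergodicity. For Hecke eigenfunctions it was proved by E. Lindenstrauss \cite{Lin} on compact congruence surfaces, and it is also known on compact congruence quotients of products of hyperbolic planes (see \cite{SS}).

The restriction problem asks whether the convergence survives on a submanifold $\Sigma\subset Y$ with induced measure $\mu_\Sigma$, i.e. whether
\begin{align}\label{quer}
\int_\Sigma \psi|\phi|^2d\mu_\Sigma\to\int_\Sigma\psi\, d\mu_\Sigma
\end{align}
for $\psi\in C_c^\infty(\Sigma)$. This is a stronger kind of statement. It implies that the restricted $L^2$-norms are locally bounded, whereas the general upper bound for these norms is a power of the eigenvalue \cite{BGT}.

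When the geodesic flow is ergodic, J. Toth and S. Zelditch \cite{TZ} and S. Dyatlov and M. Zworski \cite{DZ} proved equidistribution on hypersurfaces which satisfy an asymmetry condition. Their results hold along a subsequence of density one which depends on $\Sigma$. H. Christianson, Toth and Zelditch \cite{CTZ} showed that quantum unique ergodicity passes to a weighted combination of the Dirichlet and Neumann data, but this does not give (\ref{quer}). On the modular surface A. Ghosh, A. Reznikov and Sarnak \cite{GRS} bounded the restricted norms on closed horocycles and on the imaginary axis. M. Young \cite{You} proved equidistribution of Eisenstein series on the imaginary axis and conjectured it for even cusp forms, and Q. Sun and Q. Zhang \cite{SZ} have recently derived his conjecture from the Lindel\"of hypothesis. These arithmetic results use a Fourier expansion along $\Sigma$. As far as we know, (\ref{quer}) has not been proved for all hypersurfaces for any sequence of Hecke--Maass forms on a compact locally symmetric space of non-compact type, even under the Lindel\"of hypothesis.

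In this paper we obtain such a result in large rank. Let $F$ be a totally real field of degree $n$, and let $B$ be a quaternion division algebra over $F$ which splits at every real place. We fix a level and let $X$ be the corresponding congruence manifold (see Section \ref{notation}). We also fix a connected component $Y=\Gamma\backslash\UH^n$ of $X$, where $\UH$ is the upper half-plane. For $t\ge2$ let $\FF(t)$ be the set of Hecke--Maass forms $\phi$ on $X$ such that $|\phi|^2$ has mean $1$ on $X$ and the spectral parameters satisfy
\begin{align*}
t^{1/2}\le t_j\le t,\qquad j=1,\dots,n.
\end{align*}
Let $m(\phi)$ be the mean of $|\phi|^2$ on $Y$. It equals $1$ if $X$ is connected or if $\phi$ is not dihedral.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $\Sigma\subset Y$ be any smooth submanifold of codimension at most $cn$, and let $\psi\in C_c^\infty(\Sigma)$. Then
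\begin{align}\label{mainest}
\int_\Sigma\psi|\phi|^2d\mu_\Sigma=m(\phi)\int_\Sigma\psi\, d\mu_\Sigma+O_{X,\Sigma,\psi}(t^{-cn})
\end{align}
for every dihedral $\phi\in\FF(t)$. If the Lindel\"of hypothesis holds for $\GL(3)\times\GL(2)$ over $F$, then (\ref{mainest}) holds for every $\phi\in\FF(t)$.
\end{theorem}

By the Weyl law the forms in $\FF(t)$ belong to $\asymp t^{2n}$ automorphic representations. We can treat all but a small power of this number unconditionally:

\begin{theorem}\label{sparse}
For $0<\gamma\le1$ there is a constant $c>0$, depending only on $\gamma$, with the following property. For each $t$ there is a set of $O_{X,\gamma}(t^{\gamma n})$ automorphic representations such that every $\phi\in\FF(t)$ not lying in one of them satisfies (\ref{mainest}) for all $\Sigma$ of codimension at most $cn$ and all $\psi\in C_c^\infty(\Sigma)$. The implied constant in (\ref{mainest}) may now also depend on $\gamma$.
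\end{theorem}

The smooth weight can be removed in the usual way:

\begin{theorem}\label{sets}
Let $\Sigma$ and $\phi$ be as in Theorem \ref{main} or Theorem \ref{sparse}, and let $A\subset\Sigma$ be compact and Jordan measurable. Then
\begin{align*}
\int_A|\phi|^2d\mu_\Sigma=m(\phi)\mu_\Sigma(A)+o(1)
\end{align*}
as $t\to\infty$. In particular $\Vert\phi\Vert_{L^2(A)}\asymp1$ for large $t$ if $\mu_\Sigma(A)>0$ and $m(\phi)\gg1$.
\end{theorem}

Thus every hypersurface is covered as soon as $n\ge1/c$. Our constant $c$ is very small, and we prove nothing new in low degree. On the other hand one cannot expect more than a range of codimensions which is linear in $n$. There are elements of $B^\times$ which act on $\UH^n$ as a product of $n$ reflections, and a form which is odd under one of them vanishes on a submanifold of codimension $n$.

The proof has two parts. The first follows the strategy of W. Luo and Sarnak \cite{LS}, which reduces equidistribution to subconvexity by a spectral expansion. It was carried over to Eisenstein series over totally real fields by J. Truelsen \cite{Tru}. It was applied to dihedral forms in \cite{Sar} and \cite{LY}, and over number fields by P. Humphries and L. Yang \cite{HY}. The use of zero density estimates to obtain a sparse exceptional set is taken from Humphries and J. Thorner \cite{HT2}. We exploit the fact that the subconvexity exponent of P. Michel and A. Venkatesh \cite{MV} does not depend on the field. The saving is therefore a power of $t^n$, while freezing one of the $n$ variables costs only a bounded power of $t$.

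This does not suffice for a general $\Sigma$, whose normal directions involve all $n$ variables. In the second part we show that $|\phi|^2-m(\phi)$ is almost orthogonal to $e^{i\Phi}$ for every smooth phase $\Phi$ of polynomial size. We apply a spectral projector and the Cauchy--Schwarz inequality in a small block of variables. As in van der Corput's method this replaces $\Phi$ by a difference of two nearby values, which is a smaller phase in the remaining variables. After a bounded number of steps, each using a new block, the oscillation has disappeared.

\section{Notation and Terminology}\label{notation}
Let $\A$ be the adele ring of $F$ and let $\GG=B^\times/F^\times$, regarded as an algebraic group over $F$. The identity component of $\GG(F\otimes_\Q\R)$ is $G=\PSL(2,\R)^n$, and we put $K=\mathrm{PSO}(2)^n$, so that $G/K=\UH^n$. Fix a compact open subgroup $U=\prod_vU_v$ of the finite adelic points of $\GG$ and put
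\begin{align*}
\XX=\GG(F)\backslash\GG(\A)/U,\qquad X=\XX/K.
\end{align*}
Both spaces are compact, and $\XX$ is a finite union of $G$-orbits. We give $\XX$ the Haar probability measure and take $U$ so small that $X$ is a manifold. Choose $x_0\in\XX$ above $Y$. We regard a function $\phi$ on $X$ also as a function on $\UH^n$, by $\phi(g\cdot i)=\phi(x_0g)$.

Let $\Delta_j=-y_j^2(\partial^2/\partial x_j^2+\partial^2/\partial y_j^2)$. A Hecke--Maass form is a non-zero $UK$-invariant vector $\phi$ in an infinite-dimensional irreducible automorphic representation $\pi$ of $\GG(\A)$. Its spectral parameters are given by $\Delta_j\phi=(1/4+t_j^2)\phi$. For $\phi\in\FF(t)$ we write
\begin{align*}
T=t_1\cdots t_n,\qquad\text{so that}\qquad t^{n/2}\le T\le t^n.
\end{align*}

The $L$-functions and the analytic conductor $C(\pi)$ of $\pi$ are those of its Jacquet--Langlands transfer to $\GL(2)$. Our $L$-functions do not include archimedean factors. The finite part of the conductor and the multiplicity of $\pi_\infty$ in $\pi^U$ are bounded in terms of $U$.

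We call $\phi$ dihedral if the transfer of $\pi$ is induced from a Gr\"ossencharacter $\chi$ of a quadratic extension $E/F$. Such forms are plentiful. If $E$ is totally real and inert where $B$ ramifies, and $U$ is small enough, then by Dirichlet's unit theorem their parameters $(t_1,\dots,t_n)$ include a translate of a lattice in $\R^n$. By strong approximation the locally constant functions on $X$ are spanned by quadratic characters of the reduced norm. A non-dihedral $\pi$ is orthogonal to its non-trivial twists, which explains why $m(\phi)=1$ in that case. We always have $m(\phi)\ll1$.

For $J\subset\{1,\dots,n\}$ we let $J^c$ be the complement, and we let $\UH^J$ and $G_J$ be the products of the corresponding factors. Integrals over $\UH^J$ are taken with respect to hyperbolic measure unless otherwise stated. If $P_j$ is an operator acting in the $j$-th variable, we write $P_J=\prod_{j\in J}P_j$.

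Implied constants may depend on $X$, hence on $n$, and on the fixed exponents $\epsilon,\beta,\gamma,\delta$. It is only the exponents that must be independent of the field. We may assume that $t$ is large, since otherwise $\phi$ lies in a fixed finite-dimensional space.

\section{The Spherical Function}
For $r\in\R$ the spherical function on $\UH$ with eigenvalue $1/4+r^2$ is, as a function of the distance $s$,
\begin{align*}
\omega_r(s)=\frac{\sqrt2}{\pi}\int_0^s\frac{\cos(rv)\,dv}{\sqrt{\cosh s-\cosh v}}.
\end{align*}
We have $|\omega_r(s)|\le\omega_r(0)=1$, and $1-\omega_r(s)\ll(1+|r|)s$ for $s\le1$. Estimating the range $v\ge s-1/|r|$ trivially and the rest by the second mean value theorem we get
\begin{align}\label{sph1}
\omega_r(s)\ll(|r|\sinh s)^{-1/2}\qquad(|r|\ge1),
\end{align}
and hence
\begin{align}\label{sph2}
\omega_r(s)\ll(1+|r|s)^{-1/2}\qquad(r\in\R,\ s\le1).
\end{align}

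We recall some facts about radial kernels (see \cite{Hel} Chapter IV). An integral operator on $\UH$ with a compactly supported radial kernel $k(\dist(z,w))$ multiplies every eigenfunction with eigenvalue $1/4+r^2$ by
\begin{align*}
\widehat k(r)=2\pi\int_0^\infty k(s)\omega_r(s)\sinh s\,ds.
\end{align*}
Its norm on $L^2(\UH)$ is $\sup_{r\in\R}|\widehat k(r)|$. For smooth $k$ we have the inversion formula
\begin{align}\label{inversion}
k(s)=\frac1{2\pi}\int_0^\infty\widehat k(r)\omega_r(s)\,r\tanh(\pi r)\,dr.
\end{align}

Let $t^{-1/2}\le\rho\le1/4$, so that $\rho t_j\ge1$. We define four operators in the $j$-th variable.

Fix an even function $h\ge0$ on $\R$ with $h(0)=1$ whose Fourier transform is smooth and supported in $[-1,1]$. Let $R_j$ be the operator with transform
\begin{align*}
\frac{h(\rho(r-t_j))+h(\rho(r+t_j))}{1+h(2\rho t_j)}.
\end{align*}
By the Paley--Wiener theorem its kernel is smooth, real and supported in $s\le\rho$. It fixes every eigenfunction with eigenvalue $1/4+t_j^2$. Let $k_j$ be the kernel of $R_j^2$, and let $M_j$ be the operator with kernel $\ell_j=k_j\omega_{t_j}$. Both kernels are supported in $s\le2\rho$.

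Finally let $P_j$ be the operator whose kernel $p\ge0$ is a fixed smooth radial bump function, rescaled to have support in $s\le\rho^2$ and total mass $1$. Put $Q_j=1-P_j$. Differentiating the kernel we see that
\begin{align}\label{lowpass}
\Vert(1+\Delta_j)^2P_ja\Vert_\infty\ll\rho^{-8}\Vert a\Vert_\infty.
\end{align}

\begin{lemma}\label{kernels}
We have $\Vert k_j\Vert_{L^1(\UH)}\ll t^{1/2}$, and the norm of $Q_jM_jQ_j$ on $L^2(\UH)$ is $O(\rho^{1/2})$.
\end{lemma}
\begin{proof}
For $s\le2\rho$ it follows from (\ref{sph2}), (\ref{inversion}) and $\rho t_j\ge1$ that
\begin{align*}
k_j(s)\ll s^{-1/2}\int_0^\infty\frac{r^{1/2}\,dr}{(1+\rho|r-t_j|)^4}\ll\frac1\rho\left(\frac{t_j}{s}\right)^{1/2}.
\end{align*}
This gives the first claim. Together with (\ref{sph2}) it also gives $\ell_j(s)\ll1/(\rho s)$, so that
\begin{align*}
\widehat\ell_j(r)\ll\frac1\rho\int_0^{2\rho}\frac{ds}{(1+|r|s)^{1/2}}\ll(1+\rho|r|)^{-1/2}\le\bigl(\rho(1+|r|)\bigr)^{-1/2}.
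\end{align*}
On the other hand $1-\widehat p(r)\ll\min\{1,\rho^2(1+|r|)\}$, and hence
\begin{align*}
(1-\widehat p(r))^2\ll\bigl(\rho^2(1+|r|)\bigr)^{1/2}.
\end{align*}
The product of the two bounds is $\rho^{1/2}$.
\end{proof}

\section{The Spectral Decomposition}
Consider the left invariant vector fields on the $j$-th factor of $G$ given by
\begin{align*}
V_{1,j}=\tfrac12\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right),\qquad
V_{2,j}=\tfrac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right),\qquad
V_{3,j}=\tfrac12\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right),
\end{align*}
and put $\Lambda_j=1-V_{1,j}^2-V_{2,j}^2-V_{3,j}^2$ and $\Lambda=\Lambda_1\cdots\Lambda_n$. The $\Lambda_j$ commute, and they are self-adjoint and at least $1$ on $L^2(\XX)$. On $K$-invariant functions $\Lambda_j=1+\Delta_j$.

The space $L^2(\XX)$ is the orthogonal sum of the locally constant functions and the spaces $\sigma^U$, where $\sigma$ runs through the infinite-dimensional automorphic representations with $\sigma^U\ne0$. The letter $\sigma$ will always denote such a representation. In each $\sigma^U$ we choose an orthonormal basis of pure tensors which are weight vectors for $K$, and we let $\BB$ be the union of these bases.

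If $u\in\BB\cap\sigma$ has weight $2l_j$ and Casimir eigenvalue $\lambda_j$ at the $j$-th place, then $u$ is an eigenfunction of $\Lambda_j$ with eigenvalue $\Lambda_j(u)=1+\lambda_j+2l_j^2$. Here either $\lambda_j>0$, or $\lambda_j=b(1-b)$ for an integer $1\le b\le|l_j|$. It follows that
\begin{align}\label{conductor}
C(\sigma)\ll\Lambda(u),
\end{align}
and that $C(\sigma)\asymp\Lambda(u)$ if all the $|l_j|$ are minimal.

The operator $\Lambda_j$ is elliptic of order $2$ on a group of dimension $3$. Applying the Sobolev inequality in one factor at a time we get
\begin{align}\label{sobolev}
\sup_{g\in\Omega}|f(g)|^2\ll\sum_{I\subset J}\int_{\Omega'}|\Lambda_If(g)|^2dg
\end{align}
for smooth $f$ on $G_J$. Here $\Omega\subset G_J$ is compact and $\Omega'$ is a suitable larger compact set.

\begin{lemma}\label{trace}
We have $\sum_{u\in\BB}\Lambda(u)^{-2}\ll1$. The number of $\sigma$ with $C(\sigma)\le Z$ is $O(Z^2)$.
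\end{lemma}
\begin{proof}
By (\ref{sobolev}) we have $\Vert f\Vert_\infty\ll\Vert\Lambda f\Vert_2$ on $\XX$. By duality $\sum_u|u(x)|^2\Lambda(u)^{-2}\ll1$ uniformly in $x$, and we integrate over $x$. The second claim follows by keeping one vector of minimal weight from each $\sigma$.
\end{proof}

\section{The Triple Product Formula}
Let $S$ consist of the real places, the places where $B$ ramifies, and the finite places where $U_v$ is not a hyperspecial maximal compact subgroup. A superscript $S$ means that the Euler factors at $S$ are omitted. We need the formula of A. Ichino (\cite{Ich} Theorem 1.1) in the following form:

\begin{theorem}\label{ichino}
For $i=1,2,3$ let $f_i=\otimes_vf_{i,v}$ be a smooth $U$-invariant unit vector in an infinite-dimensional automorphic representation $\pi_i$ of $\GG(\A)$, with $\Vert f_{i,v}\Vert=1$. Then
\begin{align*}
\left|\int_\XX f_1f_2f_3\right|^2=C_0\frac{L^S(1/2,\pi_1\times\pi_2\times\pi_3)}{\prod_{i=1}^3L^S(1,\Ad\pi_i)}\prod_{v\in S}I_v,
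\end{align*}
where $C_0$ depends only on $B$, $S$ and the Haar measures, and
\begin{align*}
I_v=\int_{\GG(F_v)}\prod_{i=1}^3\langle\pi_{i,v}(g)f_{i,v},f_{i,v}\rangle\,dg.
\end{align*}
\end{theorem}

We also need three standard estimates. The first is the convexity bound $L(1/2,\sigma)\ll C(\sigma)^{1/4+\epsilon}$. The second is the Hoffstein--Lockhart bound $L(1,\Ad\sigma)\gg C(\sigma)^{-\epsilon}$ (see \cite{BH} for totally real fields).

For the third let $\Xi$ be the Harish-Chandra function of $\PGL(2,F_v)$. It lies in $L^{2+\epsilon}$, and at a real place it is $\omega_0$. Let $f$ be a unit vector in a local component $\tau$ of a cuspidal representation of $\PGL(2)$, and assume that its translates under the standard maximal compact subgroup span a space of bounded dimension. Then
\begin{align}\label{decay}
\langle\tau(g)f,f\rangle\ll\Xi(g)^{3/4}.
\end{align}
This follows from the bounds for matrix coefficients in \cite{MV} Section 2.5 and the exponent $7/64$ towards the Ramanujan conjecture \cite{BB}, since $1-2\cdot\frac7{64}>\frac34$.

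\begin{lemma}\label{triple}
Let $\phi\in\FF(t)$ belong to $\pi$, and let $g_0$ lie in a fixed compact subset of $G_J$. Let $W_1$ and $W_2$ be fixed monomials in the $V_{i,j}$ with $j\in J$, whose degrees add up to $e$. Put $\phi_1=W_1\pi(g_0)\phi$ and $\phi_2=W_2\phi$. Then for $u\in\BB\cap\sigma$
\begin{align*}
|\langle\phi_1\overline{\phi_2},u\rangle|^2\ll t^{2e+|J|}\,T^{-1+\epsilon}\,C(\sigma)^{1/2}\,|L(1/2,\Ad\pi\times\sigma)|.
\end{align*}
\end{lemma}
\begin{proof}
We can write $\phi_1=\pi(g_0)W_1'\phi$, where $W_1'$ is a combination with bounded coefficients of monomials of the same degree as $W_1$. By the formulas for the raising and lowering operators, $W_1'\phi$ and $W_2\phi$ involve a bounded number of weights and $\Vert\phi_1\Vert\Vert\phi_2\Vert\ll t^e$. The form $\phi$ is a sum of $O(1)$ orthogonal pure tensors with the same archimedean component. We may therefore assume that $\phi_1$ and $\phi_2$ are pure tensors, and apply Theorem \ref{ichino} to the normalizations of $\phi_1$, $\overline{\phi_2}$ and $\overline u$.

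We have $I_v\ll1$ for every $v\in S$. If $B$ ramifies at $v$ this holds because $\GG(F_v)$ is compact. Otherwise it follows from (\ref{decay}), since $\Xi^{9/4}$ is integrable and $\Xi(g_0^{-1}gg_0)\asymp\Xi(g)$.

At a real place $j\notin J$ the first two vectors are spherical, and (\ref{sph1}) gives the better bound
\begin{align*}
I_j\ll\int_0^\infty\omega_{t_j}(s)^2\omega_0(s)^{3/4}\sinh s\,ds\ll\frac1{t_j}.
\end{align*}
Hence $\prod_{v\in S}I_v\ll t^{|J|}/T$. Finally
\begin{align*}
L^S(s,\pi\times\pi\times\sigma)=L^S(s,\sigma)L^S(s,\Ad\pi\times\sigma).
\end{align*}
Since $3\cdot\frac7{64}<\frac12$, restoring the finite Euler factors at $S$ changes each $L$-value in Theorem \ref{ichino} by a factor $\asymp1$. The lemma now follows from the convexity and Hoffstein--Lockhart bounds.
\end{proof}

\section{The Rankin--Selberg $L$-function}
Let $0<\delta\le1$. We call a family of forms $\phi\in\FF(t)$, with $t$ varying, \emph{$\delta$-subconvex} if
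\begin{align}\label{subconvex}
L(1/2,\Ad\pi\times\sigma)\ll T^{1-\delta}C(\sigma)
\end{align}
uniformly over the family and over all $\sigma$. The analytic conductor of this $L$-function is $O(T^4C(\sigma)^3)$. Thus the convexity bound is
\begin{align}\label{convex}
L(1/2,\Ad\pi\times\sigma)\ll T^{1+\epsilon}C(\sigma)^{3/4+\epsilon},
\end{align}
and under the Lindel\"of hypothesis the family of all forms is $\frac12$-subconvex.

For dihedral forms we use the theorem of Michel and Venkatesh (\cite{MV} Theorem 1.1):

\begin{theorem}\label{mv}
There is an absolute constant $\delta_0>0$ such that $L(1/2,\Pi)\ll_EC(\Pi)^{1/4-\delta_0}$ for every number field $E$ and every unitary cuspidal representation $\Pi$ of $\GL(1)$ or $\GL(2)$ over $E$.
\end{theorem}

\begin{proposition}\label{dihedral}
The dihedral forms are $4\delta_0$-subconvex.
\end{proposition}
\begin{proof}
Let $\pi$ be induced from the character $\chi$ of $E$. Since the finite conductor of $\pi$ is bounded, only finitely many fields $E$ occur. Let $\chi'$ be the Galois conjugate of $\chi$, let $\chi_E$ be the quadratic character of $E/F$, and let $\sigma_E$ be the base change of $\sigma$. Then
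\begin{align*}
L(s,\Ad\pi\times\sigma)=L(s,\sigma\otimes\chi_E)\,L(s,\sigma_E\otimes\chi/\chi').
\end{align*}
The two factors have analytic conductors $O(C(\sigma))$ and $O(T^4C(\sigma)^2)$. The second is either a cuspidal $\GL(2)$ $L$-function over $E$ or a product of two Hecke $L$-functions. By Theorem \ref{mv} the product is $O(T^{1-4\delta_0}C(\sigma)^{3/4})$ at $s=1/2$.
\end{proof}

For the other forms we use the zero density estimate of Humphries and Thorner. The following is a weak form of \cite{HT1} Theorem 1.1:

\begin{theorem}\label{density}
There is an absolute constant $A_0\ge1$ with the following property. Let $0<\beta<1/2$ and $H,Z\ge1$, and let $\mathcal S$ be a set of cuspidal representations of $\PGL(3)$ over $F$ of analytic conductor at most $Z$. Then for each $\sigma$ the functions $L(s,\Pi\times\sigma)$, $\Pi\in\mathcal S$, have in total
\begin{align*}
O_{F,\beta}\left((|\mathcal S|\,Z\,C(\sigma)H^n)^{A_0\beta}\right)
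\end{align*}
zeros with $\Re(s)\ge1-\beta$ and $|\Im(s)|\le H$.
\end{theorem}

\begin{proposition}\label{most}
Let $0<\gamma\le1$ and $\beta=\gamma/(8A_0+2)$. After removing $O(t^{\gamma n})$ representations for each $t$, the non-dihedral forms in $\FF(t)$ are $\beta/5$-subconvex.
\end{proposition}
\begin{proof}
If $C(\sigma)>t^{\beta n}\ge T^\beta$, then (\ref{subconvex}) with $\delta=\beta/5$ follows from (\ref{convex}). By Lemma \ref{trace} there are $O(t^{2\beta n})$ other $\sigma$, and there are $O(t^{4n})$ representations $\pi$ to consider.

For non-dihedral $\pi$ the lift $\Ad\pi$ is cuspidal \cite{GJ} and has analytic conductor $O(t^{2n})$. It determines $\pi$ up to a quadratic twist (\cite{Ram} Theorem 4.1.2), and only $O(1)$ such twists are unramified outside $S$. We remove every $\pi$ such that, for some $\sigma$ with $C(\sigma)\le t^{\beta n}$, the function $L(s)=L(s,\Ad\pi\times\sigma)$ has a zero with $\Re(s)\ge1-\beta$ and $|\Im(s)|\le t$. By Theorem \ref{density} their number is
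\begin{align*}
\ll t^{2\beta n}\,t^{8A_0\beta n}=t^{\gamma n}.
\end{align*}

For the remaining pairs we use Littlewood's argument. The function $L(s)$ is entire, and it is bounded by a power of $t$ for $\Re(s)\ge0$ and $|\Im(s)|\le t$. Let $|y|\le t/2$ and consider discs centered at $3+iy$. On the disc of radius $1$ we have $\log L(s)\ll1$. On the disc of radius $2+3\beta/4$ the Borel--Carath\'eodory theorem gives $\log L(s)\ll\log t$. By the three circles theorem $\log L(s)=o(\log t)$ on the disc of radius $2+\beta/2$. Hence
\begin{align*}
L(1-\beta/2+iy)\ll t^\epsilon.
\end{align*}

Put $q=T^4C(\sigma)^3$. The functional equation gives
\begin{align*}
L(\beta/2+iy)\ll q^{(1-\beta)/2}(1+|y|)^{3n}t^\epsilon.
\end{align*}
We apply the maximum principle to $L(s)q^{(s-1/2)/2}e^{(s-1/2)^2}$ on the rectangle $\beta/2\le\Re(s)\le1-\beta/2$, $|\Im(s)|\le t/2$. The horizontal sides are negligible, and we obtain
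\begin{align*}
L(1/2)\ll q^{(1-\beta)/4}t^\epsilon\ll T^{1-\beta/5}C(\sigma).
\end{align*}
This is the required bound.
\end{proof}

\section{Quantum Unique Ergodicity on Submanifolds}
From now on $\phi\in\FF(t)$ runs through a $\delta$-subconvex family, and we put $\eta=\delta/6$. For $w,w'\in\UH^J$ let
\begin{align*}
\omega_J(w,w')=\prod_{j\in J}\omega_{t_j}(\dist(w_j,w_j')).
\end{align*}
This is the two-point correlation predicted by M. Berry's random wave model \cite{Ber}. For $a\in C_c^\infty(\UH^{J^c})$ we measure the deviation from it by
\begin{align*}
D_J(w,w';a)=\int_{\UH^{J^c}}a(z)\left(\phi(w,z)\overline{\phi(w',z)}-m(\phi)\omega_J(w,w')\right)dz.
\end{align*}
Note that there is no averaging over $w$ and $w'$. In all estimates below, $w$, $w'$ and the support of $a$ are confined to fixed compact sets, on which the implied constants may depend.

The last two sections are devoted to the following two estimates.

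\begin{theorem}\label{smooth}
For every proper subset $J\subset\{1,\dots,n\}$ we have
\begin{align*}
D_J(w,w';a)\ll t^{7|J|-\eta n}\Bigl\Vert\prod_{j\notin J}(1+\Delta_j)^2a\Bigr\Vert_\infty.
\end{align*}
\end{theorem}

In particular, if $7|J|\le\eta n$ and $\Omega\subset\UH^{J^c}$ is compact, then
\begin{align}\label{localmass}
\int_\Omega|\phi(w,z)|^2dz\ll1.
\end{align}

\begin{theorem}\label{oscillating}
There is a constant $0<c'\le\eta$, depending only on $\delta$, with the following property. Assume that $c'n\ge1$ and $|J|\le c'n$. Let $\psi$ and $\Phi$ be smooth functions on $\UH^{J^c}$, with $\Phi$ real and $\psi$ supported in a fixed compact set. Assume that each derivative of $\psi$ and of $t^{-2}\Phi$ is $O(1)$ on compact sets. Then
\begin{align*}
D_J(w,w';\psi e^{i\Phi})\ll t^{-c'n}.
\end{align*}
\end{theorem}

We first show how they imply the results in the introduction.

\begin{proof}[Proof of Theorems \ref{main} and \ref{sparse}]
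By Propositions \ref{dihedral} and \ref{most} and the remark after (\ref{convex}), it suffices to prove (\ref{mainest}) for a $\delta$-subconvex family with $c=c'/8$. Let $\kappa\le cn$ be the codimension of $\Sigma$. By a partition of unity we may assume that $\psi$ has small support, and lift $\Sigma$ to $\UH^n$. If $\kappa=0$ we apply Theorem \ref{smooth} with $J=\emptyset$. So let $\kappa\ge1$, which implies $c'n\ge1$.

Near the support of $\psi$ the submanifold is a graph, on which $\kappa$ of the real coordinates $x_1,y_1,\dots,x_n,y_n$ are smooth functions of the others. Let $J$ be the set of indices of these $\kappa$ coordinates, so that $|J|\le\kappa$. Then $\Sigma$ is parametrized by $(v,z)\mapsto(\zeta(v,z),z)$, where $z\in\UH^{J^c}$, $v\in\R^{2|J|-\kappa}$ and $\zeta$ takes values in $\UH^J$. We absorb the density of $\mu_\Sigma$ into $\psi$ and fix $v$, which we drop from the notation. It is then enough to bound
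\begin{align*}
\mathcal E=\int_{\UH^{J^c}}\psi(z)\left(|\phi(\zeta(z),z)|^2-m(\phi)\right)dz
\end{align*}
uniformly in $v$.

We regard $\UH^J$ as a subset of $\R^{2|J|}$ and extend $\zeta$ from a neighborhood of the support of $\psi$ to a smooth map $\UH^{J^c}\to\R^{2|J|}$. Choose $\psi_0\in C_c^\infty(\UH^J)$ equal to $1$ on $\zeta(\operatorname{supp}\psi)$ and put
\begin{align*}
\Psi(\xi,z)=\int\psi_0(w)\left(|\phi(w,z)|^2-m(\phi)\right)e^{-i\xi\cdot w}dw,
\end{align*}
where $dw$ is Lebesgue measure. Fourier inversion gives
\begin{align*}
\mathcal E=(2\pi)^{-2|J|}\int_{\R^{2|J|}}\int_{\UH^{J^c}}\psi(z)e^{i\xi\cdot\zeta(z)}\Psi(\xi,z)\,dz\,d\xi.
\end{align*}

By elliptic regularity $\partial^\alpha\phi\ll_\alpha t^{2n+|\alpha|}$ on compact sets. Integration by parts therefore gives $\Psi(\xi,z)\ll_Nt^{4n}(t/|\xi|)^N$ for every $N$, and the range $|\xi|>t^2$ contributes $O(t^{-n})$.

For $|\xi|\le t^2$ the inner integral equals
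\begin{align*}
\int\psi_0(w)e^{-i\xi\cdot w}D_J(w,w;\psi e^{i\xi\cdot\zeta})\,dw,
\end{align*}
which is $O(t^{-c'n})$ by Theorem \ref{oscillating}. This range has volume $O(t^{4\kappa})$. Hence $\mathcal E\ll t^{4\kappa-c'n}\le t^{-c'n/2}$, and (\ref{mainest}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sets}]
Given $\epsilon>0$ we choose $\psi_\pm\in C_c^\infty(\Sigma)$ with $\psi_-\le1_A\le\psi_+$ and $\int_\Sigma(\psi_+-\psi_-)d\mu_\Sigma<\epsilon$. We apply (\ref{mainest}) to both functions, let $t\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\section{Proof of Theorem \ref{smooth}}
Write $w=g_1\cdot i$ and $w'=g_2\cdot i$ with $g_1,g_2$ in a fixed compact subset of $G_J$, and put $g_0=g_2^{-1}g_1$. Consider the function
\begin{align*}
f(x)=\phi(xg_0)\overline{\phi(x)}
\end{align*}
on $\XX$. Let $f_0$ be obtained from $f$ by subtracting its mean on each $G$-orbit. The mean value property of eigenfunctions gives
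\begin{align*}
\int_K\phi(xkg_0)\,dk=\omega_J(w,w')\phi(x).
\end{align*}
Hence the mean of $f$ on $x_0G$ is $m(\phi)\omega_J(w,w')$, and
\begin{align*}
D_J(w,w';a)=\int_{G_{J^c}}a(g\cdot i)f_0(x_0g_2g)\,dg.
\end{align*}

Put $b=\prod_{j\notin J}(1+\Delta_j)^2a$ and $f_1=\Lambda_{J^c}^{-2}f_0$. The function $f_1$ is smooth, and integration by parts gives
\begin{align*}
D_J(w,w';a)=\int_{G_{J^c}}b(g\cdot i)f_1(x_0g_2g)\,dg.
\end{align*}
We apply the Cauchy--Schwarz inequality in $g$ and then (\ref{sobolev}) in $g_2$. A compact subset of $G$ maps to $\XX$ with bounded multiplicity, and $\Lambda_j\ge1$ for all $j$. Therefore
\begin{align}\label{reduction}
D_J(w,w';a)\ll\Vert b\Vert_\infty\Vert\Lambda_Jf_1\Vert_{L^2(\XX)}.
\end{align}

Since $\Lambda_J\Lambda_{J^c}^{-2}=\Lambda^{-2}\Lambda_J^3$, Parseval's identity gives
\begin{align*}
\Vert\Lambda_Jf_1\Vert_{L^2(\XX)}^2=\sum_{u\in\BB}\Lambda(u)^{-4}|\langle\Lambda_J^3f,u\rangle|^2.
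\end{align*}
By the Leibniz rule $\Lambda_J^3f$ is a fixed linear combination of products $\phi_1\overline{\phi_2}$ as in Lemma \ref{triple}, with $e\le6|J|$. That lemma, together with (\ref{subconvex}) and (\ref{conductor}), shows that for $u\in\BB\cap\sigma$
\begin{align*}
|\langle\Lambda_J^3f,u\rangle|^2\ll t^{13|J|}T^{-\delta+\epsilon}C(\sigma)^{3/2}\ll t^{13|J|}T^{-2\delta/3}\Lambda(u)^2.
\end{align*}
By Lemma \ref{trace} and $T\ge t^{n/2}$ we conclude that
\begin{align*}
\Vert\Lambda_Jf_1\Vert_{L^2(\XX)}\ll t^{7|J|}T^{-\delta/3}\le t^{7|J|-\eta n}.
\end{align*}
In view of (\ref{reduction}) this proves the theorem.\qed

\section{Proof of Theorem \ref{oscillating}}
We use the operators $P_j$, $Q_j$, $R_j$ and $M_j$ with
\begin{align*}
\rho=t^{-\eta/16}.
\end{align*}
Let $\nu\ge0$ be an integer. We say that a family of functions on $\UH^{J^c}$ has \emph{order} $\nu$ if its members can be written as $a=\psi e^{i\Phi}$, where $\Phi$ is real, $\psi$ is supported in a fixed compact set, and each derivative of $\psi$ and of $\rho^\nu\Phi$ is bounded on compact sets, uniformly over the family and in $t$. Put
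\begin{align*}
c_\nu=\frac{\eta}{28}\left(\frac{\eta}{256}\right)^\nu.
\end{align*}
We will prove by induction on $\nu$ that if $c_\nu n\ge1$ and $|J|\le c_\nu n$, then
\begin{align}\label{induction}
D_J(w,w';a)\ll t^{-c_\nu n}
\end{align}
uniformly over any family of order $\nu$. The theorem is the case $\nu=\lceil32/\eta\rceil$, for which $t^2\le\rho^{-\nu}$.

For $\nu=0$ Theorem \ref{smooth} gives the bound $t^{-3\eta n/4}$, which suffices. Now let $\nu\ge1$ and assume the claim for $\nu-1$. Put
\begin{align*}
\theta=c_{\nu-1},\qquad d=\lfloor\theta n/2\rfloor.
\end{align*}
Our assumptions imply that $\theta n\ge256$, so $d\ge\theta n/4$, and that $|J|+d\le\theta n$. Since $P_j+Q_j=1$ we have
\begin{align*}
a=\sum_{I\subset J^c}a_I,\qquad a_I=Q_IP_{J^c\setminus I}\,a.
\end{align*}
There are $O(1)$ terms, and we estimate them separately.

\medskip
\noindent\emph{The terms with $|I|<d$.} We freeze the variables in $I$. Since $\omega_I(u,u)=1$ we have
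\begin{align*}
D_J(w,w';a_I)=\int_{\UH^I}D_{J\cup I}\bigl((w,u),(w',u);a_I(u,\cdot)\bigr)\,du,
\end{align*}
where $u$ ranges over a fixed compact set. The operator $P_j$ has been applied in every remaining variable. By (\ref{lowpass}) the norm in Theorem \ref{smooth} is therefore $O(\rho^{-8n})=O(t^{\eta n/2})$. As $7\theta\le\eta/4$ we get
\begin{align*}
D_J(w,w';a_I)\ll t^{7\theta n-\eta n/2}\le t^{-\eta n/4},
\end{align*}
which is stronger than (\ref{induction}).

\medskip
\noindent\emph{The terms with $|I|\ge d$.} Choose $I_0\subset I$ with $|I_0|=d$, and let $N$ be the complement of $J\cup I_0$. Then $a_I$ is a signed sum of $O(1)$ functions $Q_{I_0}P_{N'}a$ with $N'\subset N$. In one variable we have
\begin{align*}
(P_ja)(x+iy)=\int_\UH p(\dist(i,z'))\,a(x+yz')\,dz',
\end{align*}
and for $z'$ near $i$ the map $x+iy\mapsto x+yz'$ is linear and close to the identity. Thus $P_{N'}a$ is an average of functions from a family of order $\nu$. It is therefore enough to bound $D_J(w,w';b)$ for
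\begin{align*}
b=Q_{I_0}a,
\end{align*}
where $a$ belongs to an arbitrary family of order $\nu$.

Put $f=\phi(w,\cdot)$ and $f'=\phi(w',\cdot)$. The function $b$ has integral zero, since $P_j$ preserves integrals. Moreover $R_{I_0}f'=f'$, and $R_{I_0}$ has a real symmetric kernel. Hence
\begin{align*}
D_J(w,w';b)=\int_{\UH^{J^c}}bf\,\overline{f'}=\int_{\UH^{J^c}}R_{I_0}(bf)\,\overline{f'}.
\end{align*}
The function $R_{I_0}(bf)$ is supported in a fixed compact set. By the Cauchy--Schwarz inequality and (\ref{localmass}) we get
\begin{align}\label{cauchy}
|D_J(w,w';b)|^2\ll\Vert R_{I_0}(bf)\Vert_2^2.
\end{align}

Let $k(u,u')=\prod_{j\in I_0}k_j(\dist(u_j,u_j'))$ be the kernel of $R_{I_0}^2$. The right-hand side of (\ref{cauchy}) equals
\begin{align*}
\int_{\UH^{I_0}}\int_{\UH^{I_0}}k(u,u')\int_{\UH^N}b(u,z)\overline{b(u',z)}\,\phi(w,u,z)\overline{\phi(w,u',z)}\,dz\,du\,du'.
\end{align*}
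We add and subtract $m(\phi)\omega_{I_0}(u,u')$ from the product of the two values of $\phi$. This splits the expression as $S_1+S_2$, where
\begin{align*}
S_1&=m(\phi)\int_{\UH^N}\bigl\langle M_{I_0}b(\cdot,z),b(\cdot,z)\bigr\rangle_{L^2(\UH^{I_0})}\,dz,\\
S_2&=\int_{\UH^{I_0}}\int_{\UH^{I_0}}k(u,u')\,D_{J\cup I_0}\bigl((w,u),(w,u');b(u,\cdot)\overline{b(u',\cdot)}\bigr)\,du\,du'.
\end{align*}
Since $b=Q_{I_0}a$, Lemma \ref{kernels} gives
\begin{align}\label{sone}
S_1\ll\Vert a\Vert_2^2\prod_{j\in I_0}\Vert Q_jM_jQ_j\Vert\ll\rho^{d/2}\le t^{-\eta\theta n/128}.
\end{align}

It remains to estimate $S_2$. The kernel $k(u,u')$ vanishes unless $\dist(u_j,u_j')\le2\rho$ for all $j\in I_0$. Furthermore
\begin{align*}
b(u,z)=\int_{\UH^{I_0}}a(v,z)\,d\lambda_u(v),
\end{align*}
where $\lambda_u$ is a signed measure of total variation at most $2^d$. It is independent of $z$ and supported where $\dist(u_j,v_j)\le\rho^2$ for all $j$. Thus $b(u,\cdot)\overline{b(u',\cdot)}$ is an integral, with respect to a measure of bounded total variation, of the functions
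\begin{align*}
a(v,z)\overline{a(v',z)}=\psi(v,z)\overline{\psi(v',z)}\,e^{i(\Phi(v,z)-\Phi(v',z))},\qquad\dist(v_j,v_j')\le4\rho.
\end{align*}
By the mean value theorem every $z$-derivative of $\Phi(v,z)-\Phi(v',z)$ is $O(\rho\cdot\rho^{-\nu})$ on compact sets. These functions therefore form a family of order $\nu-1$ on $\UH^N$. Since $|J\cup I_0|\le\theta n$, the induction hypothesis applies to them. With the first bound of Lemma \ref{kernels} we obtain
\begin{align}\label{stwo}
S_2\ll t^{d/2}t^{-\theta n}\le t^{-3\theta n/4}.
\end{align}

Combining (\ref{cauchy}), (\ref{sone}) and (\ref{stwo}) we find that
\begin{align*}
D_J(w,w';b)\ll t^{-\eta\theta n/256}=t^{-c_\nu n}.
\end{align*}
This completes the induction.\qed

\end{document}
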